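\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\spec}{\mathrm{Spec}\,}
\newcommand{\ok}{\overline{k}}

\begin{document}

\title[Semi-abelian reduction, extensions and biextensions]
{Semi-abelian reduction over a normal base and representability of extensions and biextensions}
\author{Claude}
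\date{Autonomous unpublished manuscript}

\subjclass{14K15; 14L15; 14A20}

\keywords{semi-abelian schemes, semi-stable reduction, monodromy, algebraic spaces, extensions, biextensions}

\begin{abstract}
Let $S$ be an excellent normal scheme of any dimension. We give necessary and sufficient conditions for an abelian variety over the function field of $S$ to extend to a semi-abelian $S$-scheme. In characteristic 0 they involve only the local monodromy groups, and an extension exists over a finite covering of $S$ if and only if these groups are virtually commutative. From this criterion we deduce that, over an arbitrary base, every semi-abelian algebraic space is a scheme. In particular, extensions and biextensions of semi-abelian schemes by semi-abelian schemes are schemes.
\end{abstract}

\maketitle

\section*{Introduction}

Grothendieck developed the theory of biextensions in~\cite{SGA7} in order to study degenerating abelian varieties. Two central results of his Expos\'e IX concern an abelian variety over a discretely valued field: it has semi-abelian reduction exactly when the inertia group acts unipotently on its Tate module, and this always happens after a finite extension of the field. Over a base of dimension at least 2 both statements are false. The usual substitute is Gabber's lemma~\cite{D2}, which gives a semi-abelian scheme only after blowing up the base.

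A second difficulty appears in higher dimension. Extensions, biextensions and quotients of group schemes are a priori only algebraic spaces, and Raynaud has constructed over the affine plane a smooth separated group algebraic space, with connected unipotent fibres, which is not a scheme (\cite{R} X 14). This is the main technical obstacle in Bertolin's study~\cite{B} of extensions and biextensions of tori and abelian schemes.

In this paper we treat both problems. Let $S$ be an excellent normal integral scheme with function field $K$, and let $A$ be an abelian variety over $K$. For a point $s$ of $S$, let $I_s$ be the inertia group at $s$. When $k(s)$ has characteristic $p>0$ we need the following condition, made precise in the Notation:
\begin{description}
\item[$(C_s)$] for every discrete valuation of $K$ centred at $s$, the $p$-divisible group of the abelian part of the reduction of $A$ is defined over $\overline{k(s)}$.
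\end{description}
It is empty when $k(s)$ has characteristic 0, and it holds when these abelian parts are ordinary. We prove the following statements (Theorems~\ref{criterion},~\ref{potential} and~\ref{repr}).

\medskip
\textbf{Theorem A}: \emph{The following conditions are equivalent:
\begin{description}
\item[$(i)$] $A$ extends to a semi-abelian $S$-scheme;
\item[$(ii)$] for each $s$, condition $(C_s)$ holds and, for some prime $\ell$ invertible at $s$, we have $(\sigma-1)(\rho-1)=0$ on $V_\ell(A)$ for all $\sigma,\rho\in I_s$;
\item[$(iii)$] for each $s$, condition $(C_s)$ holds and, for some prime $\ell$ invertible at $s$, the image of $I_s$ in $\GL(V_\ell(A))$ is commutative and none of its elements has a non-trivial root of unity as an eigenvalue.
\end{description}}

\textbf{Theorem B}: \emph{Let $\ell$ be invertible on $S$. The abelian variety $A$ extends to a semi-abelian scheme over a finite covering of $S$ if and only if, for each $s$, condition $(C_s)$ holds and the image of $I_s$ in $\GL(V_\ell(A))$ is virtually commutative. The normalization of $S$ in $K(A[\ell^2])$ is then such a covering.}

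\medskip
\textbf{Theorem C}: \emph{Over an arbitrary scheme, every semi-abelian algebraic space is a scheme.}

\medskip
We also show that every extension of a smooth commutative group scheme with connected fibres by a semi-abelian scheme is a scheme, and likewise for biextensions (Theorem~\ref{ext} and Corollary~\ref{biext}).

Theorem A makes no assumption on the singularities of the normal scheme $S$, nor on the shape of the locus where $A$ degenerates. Besides the case of dimension 1, the cases of it that we know in the literature are in characteristic 0: the case of trivial local monodromy, due to Grothendieck (\cite{G} \S4), and the case of a divisor with normal crossings on a regular scheme, due to Faltings and Chai (\cite{FC} V 6.7). The role of commutative local monodromy was discovered by Cautis~\cite{C} for complex varieties. He proved that it governs the extension of the moduli map of a family of curves, and that it forces the moduli map of a family of abelian varieties to extend to the Satake compactification. An extension of this last map does not provide a semi-abelian scheme (Remark~\ref{sharp}).

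Theorem C was known for abelian algebraic spaces (Raynaud, see \cite{FC} I 1.9), for extensions of tori by abelian schemes (\cite{B} Theorem 1.2.6), and over a base of dimension 1 (\cite{An} Theorem 4.B). The new case is that of a toric rank which varies over a base of higher dimension.

The proof of \textbf{Theorem A} starts, as in~\cite{G}, from a proper covering $S'\rightarrow S$ over which $A$ extends, and shows that nothing varies along its fibres. For a degenerating family there are three things to control: the abelian part, the character group of the toric part, and the class of the extension of the one by the other. Commutativity of the monodromy makes each of them constant, for a different reason: weights, positivity of the monodromy pairing, and non-degeneracy of the Weil pairing. The periods, which form a trivialization of the Poincar\'e biextension, then descend to $S$, and Mumford's construction gives the semi-abelian scheme. \textbf{Theorem B} follows at once. For \textbf{Theorem C} we observe that a semi-abelian algebraic space already forces condition $(ii)$, and we pass from normal bases to arbitrary ones with a theorem of Koll\'ar~\cite{Ko}.

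\section*{Notation}

Excellent schemes are Noetherian. All group spaces and all extensions are commutative. A \textbf{group space} over a scheme $S$ is a group object in algebraic spaces over $S$.

A \textbf{semi-abelian $S$-space} is a group space which is smooth, separated and of finite presentation over $S$, and whose geometric fibres are extensions of abelian varieties by tori. If it is a scheme, it is a \textbf{semi-abelian $S$-scheme}. The dimension of the torus of a fibre is its \textbf{toric rank}. We write $T_\ell$ and $V_\ell$ for the integral and rational Tate modules.

Let $S$ be a Noetherian normal integral scheme with function field $K$, and let $s$ be a point of $S$. The \textbf{inertia group} $I_s$ is the absolute Galois group of the fraction field of a strict henselization of $\cO_{S,s}$.

Let $A$ be an abelian variety over $K$ and let $\cO$ be a discrete valuation ring with fraction field $K$ which dominates $\cO_{S,s}$. After a finite extension $A$ has semi-abelian reduction at a place above $\cO$. The abelian quotient $B(\cO)$ of the geometric special fibre is the \textbf{abelian part of the reduction}. It lives over an algebraically closed extension of $k(s)$. If $k(s)$ has characteristic $p>0$, \textbf{condition $(C_s)$} says that for each such $\cO$ the $p$-divisible group $B(\cO)[p^\infty]$ comes by base change from the algebraic closure of $k(s)$.

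An algebraic space is \textbf{AF} if each finite set of its points lies in an affine open subscheme. An AF space is a scheme. A scheme which is quasi-projective over an affine scheme is AF.

\section{Homomorphisms and subtori}

We need for algebraic spaces two facts which are classical for schemes (\cite{FC} I 2.7 and 2.9). As in loc.\ cit., the main tool is the density of the torsion points. In this section $S$ is a Noetherian normal integral scheme with function field $K$, except in Lemma~\ref{limit}.

\subsection{Extension of homomorphisms}

\begin{lem}\label{hom}
Let $P$ be a smooth separated group space of finite type over $S$ with connected fibres, and let $G$ be a semi-abelian $S$-space. Then
\[\Hom(P,G)=\Hom(P_K,G_K).\]
In particular a semi-abelian $S$-space is determined by its generic fibre, up to a unique isomorphism.
\end{lem}

\begin{proof}
Uniqueness is clear. Let $f:P_K\rightarrow G_K$ be a homomorphism and let $H\subset P\times_S G$ be the schematic closure of its graph. The projection $q:H\rightarrow P$ is separated and birational, and $P$ is normal. By Zariski's main theorem it suffices to show that $q$ is quasi-finite and surjective. We may suppose $S$ strictly local and check this over the closed point $s$. Choose a prime $\ell$ invertible on $S$.

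Suppose first that $S$ is the spectrum of a discrete valuation ring. Then $H$ is a flat subgroup, so multiplication by $\ell$ on $H$ is \'etale, and each point of $H_s[\ell]$ lifts to a section $h$ of $H[\ell]$. If $q(h)$ vanishes at $s$, then $q(h)=0$ because $P[\ell]$ is \'etale and separated, and so $h=0$. Thus the kernel of $H_s\rightarrow P_s$ is a subgroup of $G_s$ without points of order $\ell$, and it is finite. Hence $q$ is an open immersion. Its image is an open subgroup, so it is all of $P$.

In general, each point of $H_s$ is the specialization of the generic point of $H$ along some discrete valuation ring. The intersection $\cO$ of this ring with $K$ is a discrete valuation ring dominating $\cO_{S,s}$, and by the first case $f$ extends to $f_\cO:P_\cO\rightarrow G_\cO$. The graph of $f_\cO$ maps into $H$, so $q$ is surjective over $s$. Moreover, if $(x,y)$ is a point of $H_s$ with values in a large enough algebraically closed field $\Omega$, then $y=\varphi(x)$, where $\varphi:P_\Omega\rightarrow G_\Omega$ is a geometric special fibre of some $f_\cO$. It remains to show that two such homomorphisms $\varphi$ and $\varphi'$ are equal.

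A point $a$ of $P_s[\ell^n]$ lifts to a section $\tilde a$ of $P[\ell^n]$. The scheme $G[\ell^n]$ is the disjoint union of copies of $S$ and of a scheme with empty closed fibre. Since $f(\tilde a)$ extends over $\cO$, it lies on one of these copies. This copy does not depend on $\cO$ and it determines $\varphi(a)$. Therefore $\psi=\varphi-\varphi'$ kills the $\ell$-power torsion of $P_\Omega$. Let $N$ be the group of $\Omega$-points of $\ker\psi$. By the snake lemma the $\ell^n$-torsion of the image of $\psi$ embeds in $N/\ell^nN$, whose order is at most the number of components of $\ker\psi$. This image is a semi-abelian variety, so it is trivial.
\end{proof}

\subsection{The case of a generic fibre containing a torus}

\begin{lem}\label{torus}
Let $G$ be a semi-abelian $S$-space and let $T=\GG_{m,S}^r$. Every closed immersion of groups $T_K\rightarrow G_K$ extends to a closed immersion $T\rightarrow G$. The quotient $G/T$ is a semi-abelian $S$-space and $G\rightarrow G/T$ is affine.
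\end{lem}

\begin{proof}
Lemma~\ref{hom} gives a homomorphism $T\rightarrow G$. If its kernel is non-trivial at a point $s$, it kills the fibre at $s$ of a subgroup $\mu_q\subset T$, with $q$ prime. There is no non-zero homomorphism from $\mu_q$ to a vector group. Hence, by induction on $n$, the map $\mu_q\rightarrow G$ is trivial over $\cO_{S,s}/\mathfrak m_s^n$ for each $n$. It is then trivial over $\cO_{S,s}$, which is absurd. So $T\rightarrow G$ is a monomorphism.

We check the valuative criterion of properness. Let $\cO$ be a discrete valuation ring over $S$, with uniformizer $\pi$ and fraction field $F$, and let $t\in T(F)$ have its image in $G(\cO)$. The closure $\overline T$ of $T_F$ in $G_\cO$ is quasi-compact. So for each character $\chi$ of $T$, some $\pi^a\chi$ is a regular function on $\overline T$. All the powers $t^n$, $n\in\ZZ$, lie in $\overline T(\cO)$, so $\pi^a\chi(t)^n\in\cO$ for all $n$. Thus $\chi(t)$ is a unit and $t\in T(\cO)$.

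Hence $T\rightarrow G$ is a closed immersion. The quotient by the free action of $T$ is then a smooth separated algebraic space with semi-abelian fibres, and $G$ is a $T$-torsor over it.
\end{proof}

\begin{lem}\label{limit}
Let $S$ be a filtered limit of Noetherian affine schemes $S_i$. Every semi-abelian $S$-space (resp.\ $S$-scheme) comes from a semi-abelian $S_i$-space (resp.\ $S_i$-scheme) for some $i$.
\end{lem}

\begin{proof}
It comes from a smooth separated group space (resp.\ scheme) of finite type with connected fibres over some $S_i$. By~\cite{EGA} IV 8.3.4 it suffices to see that the set of points of $S_i$ with semi-abelian fibre is constructible. Over a finite extension of the function field of an integral closed subscheme, the fibre either is an extension of an abelian variety by a torus or contains $\GG_a$. Each of these situations spreads to a finite covering of a dense open subset.
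\end{proof}

\section{Semi-abelian reduction}

\subsection{The case of a function field over an algebraically closed field}

The next lemma will be applied to the fibres of a proper covering of the base.

\begin{lem}\label{constant}
Let $F$ be a finitely generated extension of an algebraically closed field $k$, and let $B$ be an abelian variety over $F$. Suppose that, for some $\ell$ invertible in $k$, the absolute Galois group of $F$ acts on $V_\ell(B)$ through a commutative group. In characteristic $p>0$, suppose also that over some algebraically closed extension $\Omega$ of $F$ the $p$-divisible group of $B$ comes from $k$. Then, over a finite extension of $F$, $B$ comes from an abelian variety over $k$.
\end{lem}

\begin{proof}
We may suppose that the points of $B[\ell^2]$ are rational. There is a finitely generated subfield $k_0$ of $k$ such that $B$ comes from an abelian scheme over a smooth geometrically connected $k_0$-variety $U$, with $F=k(U)$ and with a rational point $u$. The geometric fundamental group of $U$ acts on $T_\ell(B_u)$ by commuting automorphisms congruent to 1 modulo $\ell^2$. The logarithm of this action is a linear map
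\[\mathrm H^1(U_{\overline{k_0}},\QQ_\ell)^\vee\longrightarrow\End(V_\ell(B_u))\]
which commutes with the Galois group of $k_0$. The source has weights $-1$ and $-2$, and the target is pure of weight 0 (see~\cite{D1}). So the map vanishes, and all the $\ell$-power torsion points of $B$ are rational over $F$.

Let $v:(B_1)_F\rightarrow B$ be the $F/k$-trace. Its kernel is finite, and by the Lang--N\'eron theorem $B(F)/v(B_1(k))$ is finitely generated (see~\cite{Co}). The divisible group $B[\ell^\infty](F)$ therefore lies in the image of $v$, and $v$ is an isogeny.

The part of $\ker v$ of order prime to the characteristic comes from $k$. In characteristic $p$, write $B[p^\infty]_\Omega\cong H_\Omega$ with $H$ defined over $k$. By the Dieudonn\'e--Manin classification, homomorphisms of $p$-divisible groups do not change under an extension of algebraically closed fields. So the isogeny $B_1[p^\infty]_\Omega\rightarrow H_\Omega$ induced by $v$ is defined over $k$, and so is its kernel. In all cases $\ker v$ comes from $k$, and hence so does $B$.
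\end{proof}

\subsection{Degeneration data}

We call a pair $(R,J)$ \textbf{admissible} if it is the completion of a normal domain, of finite type over a complete Noetherian local ring, along a non-zero radical ideal whose zero locus is non-empty and connected. By excellence $R$ is a normal domain, and the completions of its \'etale algebras are normal.

A \textbf{degeneration} over $(R,J)$ is a semi-abelian $R$-scheme $G$ whose generic fibre is a principally polarized abelian variety, and such that $G\otimes R/J$ is an extension of an abelian scheme by a split torus. A \textbf{degeneration datum} $(B,X,c,\tau)$ over $(R,J)$ consists of
\begin{itemize}
\item a principally polarized abelian $R$-scheme $B$, whose Poincar\'e biextension $\cP$ we regard as a biextension of $(B,B)$ by $\GG_m$;
\item a finitely generated free $\ZZ$-module $X$ and a homomorphism $c:X\rightarrow B(R)$;
\item a symmetric trivialization $\tau$ of the biextension $(c\times c)^*\cP^{-1}$ over $\Frac(R)$, such that for each $x\neq0$ the section $\tau(x,x)$ extends over $R$ and vanishes modulo $J$.
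\end{itemize}

\begin{thm}[Mumford, Faltings--Chai]\label{FC}
Over an admissible pair, the groupoid of degenerations is equivalent to the groupoid of degeneration data. If $G$ corresponds to $(B,X,c,\tau)$, the formal completion of $G$ along $J$ is that of the extension of $B$ by $\Hom(X,\GG_m)$ with class $c$. Some power of any symmetric ample invertible sheaf on the generic fibre of $G$ extends to an ample invertible sheaf on $G$.
\end{thm}

For the equivalence see~\cite{FC} II 6.2, III 7.1 and 7.2, or~\cite{L} Chapter 4. For the last assertion see~\cite{R} XI 1.13. The datum of $G$ is built from the formal completion of $G$ and from the Fourier coefficients of its theta functions. Its formation therefore commutes with injective homomorphisms of admissible pairs.

We also need an equivariant form of Gabber's lemma.

\begin{lem}\label{gabber}
Let $R$ be an excellent normal domain and let $A$ be a principally polarized abelian variety over its fraction field $K$. There are a finite Galois extension $K'/K$ and a normal integral proper $R$-scheme $S'$ with function field $K'$, such that $\Gal(K'/K)$ acts on $S'$ and $A_{K'}$ extends to a semi-abelian $S'$-scheme. The field $K'$ can be taken to contain any given finite separable extension of $K$.
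\end{lem}

\begin{proof}
The stack of principally polarized abelian varieties is open in a proper Deligne--Mumford stack $\overline{\mathcal A}_g$ over $\ZZ$, on which the universal family extends to a semi-abelian scheme (\cite{FC} IV 5.7). Consider the closure of the point defined by $A$ in $\overline{\mathcal A}_g\times\spec(R)$. By~\cite{LM-B} Theorem 16.6 it has a finite, generically \'etale covering by a scheme. A dominant component of this scheme is proper over $R$, and its function field is finite and separable over $K$. Let $K'$ be a large Galois extension containing this field. We take for $S'$ the normalization in $K'$ of the closure of the diagonal point in the product of the conjugates of this component.
\end{proof}

\subsection{The case of a complete local base}

The following proposition is the heart of the paper.

\begin{prop}\label{local}
Let $R$ be a complete Noetherian normal local domain, with closed point $s$, separably closed residue field $k$ and fraction field $K\neq R$. Let $A$ be a principally polarized abelian variety over $K$ and let $\ell$ be invertible in $R$. Suppose that
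\begin{itemize}
\item the image of $I=\Gal(K^{\mathrm{sep}}/K)$ in $\GL(V_\ell(A))$ is commutative;
\item no element of this image has a non-trivial root of unity as an eigenvalue;
\item condition $(C_s)$ holds.
\end{itemize}
Then $A$ is the generic fibre of a degeneration over $R$.
\end{prop}

\begin{proof}
Put $g=\dim A$ and $V=V_\ell(A)$. Since $R$ contains the $\ell$-power roots of unity, $I$ preserves the Weil pairing $\langle\,,\rangle$ on $V$. The hypothesis on eigenvalues will be used in the following form:
\begin{equation}\label{finite}
\begin{array}{c}
\text{if an open subgroup of $I$ acts trivially on an $I$-subquotient of $V$,}\\
\text{then $I$ acts trivially on it.}
\end{array}
\end{equation}
Choose $K'$ and $S'$ as in Lemma~\ref{gabber}, with $K'\supset K(A[\ell^2])$, and let $G'$ be the semi-abelian $S'$-scheme extending $A_{K'}$. Put $\Gamma=\Gal(K'/K)$ and $I'=\Gal(K^{\mathrm{sep}}/K')$. By Lemma~\ref{hom} the action of $\Gamma$ on $S'$ lifts to $G'$.

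Let $S_n$ be the normalization of $S'$ in $K'(A[\ell^n])$. Denote by $Z$ and $Z_n$ the reduced closed fibres of $S'$ and $S_n$. They are connected, because the rings of global functions of $S'$ and $S_n$ are domains finite over $R$, hence local. Put $\overline Z=(Z\otimes_k\ok)_{\mathrm{red}}$. The map $\overline Z\rightarrow Z$ is a universal homeomorphism.

The pull-back of $G'[\ell^n]$ to the normal scheme $S_n$ is \'etale, separated and generically constant. It is therefore a disjoint union of open subschemes $W_a$ of $S_n$, indexed by the points $a$ of $A[\ell^n]$. For $z\in Z_n$ this gives
\begin{equation}\label{fixed}
G'_z[\ell^n]=\{a\in A[\ell^n]\ :\ z\in W_a\}.
\end{equation}

\smallskip
\emph{Step 1: the toric rank is constant on $Z$.} Let $z$ be a generic point of $Z$ and let $B_z$ be the abelian quotient of $G'_z$. Choose a point above $z$ in the normalization of $S'$ in $K^{\mathrm{sep}}$. Its stabilizer in $I'$ surjects onto the absolute Galois group of $k(z)$, and (\ref{fixed}) embeds $V_\ell(G'_z)$ equivariantly in $V$. So this Galois group acts on $V_\ell(B_z)$ through a commutative group. A discrete valuation ring of $K'$ dominating $\cO_{S',z}$ induces one of $K$ dominating $R$, to which $(C_s)$ applies. By Lemma~\ref{constant}, $B_z$ comes from $\ok$ over a finite extension $F$ of the compositum $\ok\,k(z)$.

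We may suppose that $F$ splits the torus of $G'_z$. Every specialization $z'\neq z$ of $z$ is the centre of a discrete valuation ring of $F$ containing $\ok$. Over this ring, divide the pull-back of $G'$ by the torus given by Lemma~\ref{torus}. By Lemma~\ref{hom} the quotient is a constant abelian scheme. So the toric ranks at $z$ and $z'$ are equal. As $Z$ is connected, the toric rank has a constant value $r$ on it. By~\cite{FC} I 2.11 we have an exact sequence
\[0\longrightarrow T_Z\longrightarrow G'_Z\longrightarrow B_Z\longrightarrow0\]
with $T_Z$ a torus and $B_Z$ an abelian scheme.

\smallskip
\emph{Step 2: the monodromy of $Z$.} The set~(\ref{fixed}) has $\ell^{n(2g-r)}$ elements for every $z\in Z_n$. Since the $W_a$ are open, it is locally constant in $z$, hence constant. In the limit we obtain $I$-stable subspaces
\[V^t\subset V^f\subset V,\]
which are the fibres of the local systems $V_\ell(T_Z)\subset V_\ell(G'_Z)$. Grothendieck's orthogonality theorem (\cite{SGA7} Expos\'e IX 2.4), applied to a discrete valuation centred on $Z$, says that $V^t$ is the orthogonal of $V^f$.

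The trivialization~(\ref{fixed}) over $Z_n$ is equivariant under $I'$. The scheme $Z_n$ is connected and $I'$ is transitive on the geometric fibres of $Z_n\rightarrow Z$. Hence $Z_n$ maps onto a connected component of the torsor of trivializations of $G'_Z[\ell^n]$, and
\begin{equation}\label{image}
\text{$\pi_1(Z)$ and $I'$ have the same image in $\GL(V^f)$.}
\end{equation}

\smallskip
\emph{Step 3: the torus $T_Z$ is split.} Take a discrete valuation of $K'$ centred on $Z$, extend it to $K^{\mathrm{sep}}$, and use its centre as base point. Let $X$ be the character group of $T_Z$ at this point. The Weil pairing identifies $V/V^f$ with $X\otimes\QQ_\ell$. For a suitable element $\sigma$ of the inertia group of the valuation, the form
\[(x,y)\longmapsto\langle(\sigma-1)x,y\rangle\]
on $V/V^f$ is a non-zero multiple of the monodromy pairing, which is an integral and positive definite form on $X$ (\cite{SGA7} Expos\'e IX 10.4). Every element of $I$ commutes with $\sigma$ on $V$, and so preserves this form.

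The torus $T_Z$ corresponds to an action on $X$ of the enlarged fundamental group of $Z$, whose profinite completion is $\pi_1(Z)$ (\cite{SGA3} Expos\'e X \S\S6--7). Let $\Delta\subset\GL(X)$ be its image. By~(\ref{image}), $\Delta$ is a dense subgroup of the image of $I'$ in $\GL(X\otimes\QQ_\ell)$. It preserves a positive definite form on a lattice, so it is finite. By~(\ref{finite}), $I$ acts trivially on $V/V^f$ and on $V^t$. Thus $\Delta$ is trivial and $T_Z=\Hom(X,\GG_m)$.

\smallskip
\emph{Step 4: the extension $G'_Z$ is constant.} Let $U$ run through the affine open subsets of $S'$ for which $U\cap Z$ is non-empty and connected. These intersections form a basis of the topology of $Z$. The completion $R_U$ of $\cO(U)$ along $U\cap Z$ is admissible. The maps $R\rightarrow R_U$ and the restriction maps between the $R_U$ are injective. By Step 3, $G'$ is a degeneration over each $R_U$. Let $(B_U,X,c_U,\tau_U)$ be its datum. These data are compatible with restriction and with the action of $\Gamma$.

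Since the points of $A[\ell^2]$ are rational over $K'$, the group $B_Z[\ell^2]$ is constant. Choose a basis of it, and lift it to level structures on the $B_U$. Let $\cM$ be the fine moduli scheme over $R$ of principally polarized abelian varieties of dimension $g-r$ with level $\ell^2$ structure. We obtain compatible points of $\cM(R_U)$, and in particular a map $Z\rightarrow\cM$. By Step 1 this map contracts each irreducible component, so its image is one point. Hence $B_Z$ is, over $\overline Z$, a constant polarized abelian variety $B_0$. By~(\ref{image}) and~(\ref{finite}), $I$ acts trivially on $V^f/V^t=V_\ell(B_0)$.

Fix $x\in X$. The sections $c_U(x)$ define a map $c(x):\overline Z\rightarrow B_0$, and we claim that it is constant. Lift $x$ to $\tilde x\in V$ and consider the homomorphism
\[\kappa:I\longrightarrow V^f/V^t,\qquad\kappa(\sigma)=(\sigma-1)\tilde x.\]
For $\sigma,\rho\in I$ we have
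\[\langle(\sigma-1)(\rho-1)\tilde x,\tilde x\rangle
=\langle(\rho-1)\tilde x,(\sigma^{-1}-1)\tilde x\rangle
=-\langle\kappa(\rho),\kappa(\sigma)\rangle.\]
The left-hand side is symmetric in $\sigma$ and $\rho$, and the right-hand side is antisymmetric. So the image of $\kappa$ is totally isotropic for the Weil pairing of $B_0$.

Now $\kappa(\sigma)$ is determined by the action of $\sigma$ on $V^f$, through the formula
\[\langle(\sigma-1)b,\tilde x\rangle=-\langle b,\kappa(\sigma)\rangle\qquad(b\in V^f).\]
Since $V^f$ is the Tate module of the extension with class $c$, the homomorphism $\pi_1(Z)\rightarrow V_\ell(B_0)$ induced by $\kappa$ is, up to sign, the Kummer cocycle of $c(x)$. Suppose that $c(x)$ is not constant on some smooth projective curve $C\rightarrow\overline Z$. The Jacobian of $C$ then maps onto a non-zero abelian subvariety $B_1$ of $B_0$, and the image of $\pi_1(C)$ spans $V_\ell(B_1)$. The pairing of a polarization is non-degenerate on $V_\ell(B_1)$, a contradiction.

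This proves the claim. So $G'_Z$ is constant over $\overline Z$, and by~(\ref{image}) and~(\ref{finite}) the group $I$ acts trivially on $V^f$. In particular $\Gamma$ acts trivially on $X$ and respects the level structure.

\smallskip
\emph{Step 5: descent of the datum.} By the theorem on formal functions, the compatible families of elements of the $R_U$ form the ring $\mathrm H^0(S',\cO_{S'})$, which is the normalization of $R$ in $K'$. Hence
\begin{equation}\label{glue}
\text{a compatible $\Gamma$-invariant family of elements of the $R_U$ comes from $R$.}
\end{equation}
We apply this four times.

The points of $\cM(R_U)$ form a $\Gamma$-invariant family. They all factor through an affine neighbourhood of the image of $Z$. So they come from a point of $\cM(R)$, that is, from a principally polarized abelian $R$-scheme $B$ with level structure. As there are no non-trivial automorphisms, the identifications $B_U=B\otimes R_U$ are compatible with restriction and with $\Gamma$.

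In the same way, the points $c_U(x)\in B(R_U)$ form a $\Gamma$-invariant family which sends $Z$ to a single point. So they come from a homomorphism $c:X\rightarrow B(R)$.

Choose a generator of each invertible $R$-module $(c(x),c(y))^*\cP^{-1}$. The $\tau_U(x,y)$ become a compatible $\Gamma$-invariant family of non-zero elements of the fields $\Frac(R_U)$. For $x\neq0$, the element $\tau_U(x,x)$ lies in $R_U$ and vanishes on $Z$. It therefore comes from an element $\tau(x,x)$ of the maximal ideal of $R$. By bilinearity and symmetry we have, up to a unit of $R$,
\[\bigl(\tau_U(x,y)\,\tau(x,x)\,\tau(y,y)\bigr)^2=\tau(x+y,x+y)\,\tau(x,x)\,\tau(y,y).\]
Since $R_U$ is normal, the element in brackets lies in $R_U$, and by~(\ref{glue}) it comes from $R$. So the $\tau_U(x,y)$ come from an element $\tau(x,y)$ of $K^*$. We have obtained a degeneration datum $(B,X,c,\tau)$ over $R$.

Let $G$ be the corresponding degeneration. Theorem~\ref{FC} gives for each $U$ a unique isomorphism $G\otimes R_U\cong G'\otimes R_U$ which induces the identity on the data. By uniqueness these isomorphisms are compatible and $\Gamma$-invariant. The scheme of isomorphisms of polarized abelian varieties from $G_K$ to $A$ is the spectrum of a finite $K$-algebra $E$, and we have a compatible $\Gamma$-invariant family of $K$-homomorphisms $E\rightarrow\Frac(R_U)$. The elements of $E$ which are integral over $R$ span $E$. They are sent into the $R_U$, hence by~(\ref{glue}) into $R$. We get a $K$-homomorphism $E\rightarrow K$, that is, an isomorphism $G_K\cong A$.
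\end{proof}

\subsection{The case of a normal base}

From now on in this section, $S$ is an excellent normal integral scheme with function field $K$, and $A$ is an abelian variety over $K$.

\begin{thm}\label{criterion}
The following conditions are equivalent:
\begin{description}
\item[$(a)$] $A$ extends to a quasi-projective semi-abelian $S$-scheme;
\item[$(b)$] $A$ extends to a semi-abelian $S$-space;
\item[$(c)$] for each $s$, condition $(C_s)$ holds and, for each prime $\ell$ invertible at $s$, we have $(\sigma-1)(\rho-1)=0$ on $V_\ell(A)$ for all $\sigma,\rho\in I_s$;
\item[$(d)$] for each $s$, condition $(C_s)$ holds and, for some prime $\ell$ invertible at $s$, the image of $I_s$ in $\GL(V_\ell(A))$ is commutative and none of its elements has a non-trivial root of unity as an eigenvalue.
\end{description}
\end{thm}

\begin{proof}
The implication $(a)\Rightarrow(b)$ is trivial. The identity in $(c)$, for a given $\ell$, makes the image of $I_s$ commutative and unipotent, whence $(c)\Rightarrow(d)$.

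$(b)\Rightarrow(c)$: Let $G$ be the semi-abelian space, and let $s$ be a non-generic point. Over a discrete valuation ring $\cO$ centred at $s$, the space $G$ is a scheme (\cite{An} Theorem 4.B). So $B(\cO)$ is the abelian quotient of a geometric fibre of $G$ at $s$, which gives $(C_s)$. For the second assertion we may suppose $S$ strictly local. Lifting torsion points embeds $V^f=V_\ell(G_s)$ in the invariants of $I_s$. Choose a polarization of $A$. The orthogonality theorem over $\cO$ gives $(V^f)^\perp\subset V^f$. Since $\rho\in I_s$ fixes $V^f$ and preserves the pairing, the image of $\rho-1$ lies in $(V^f)^\perp$. It is therefore killed by $\sigma-1$.

$(d)\Rightarrow(a)$: By Zarhin's trick~\cite{Z}, $(A\times A^*)^4$ has a principal polarization, where $A^*$ is the dual of $A$. It satisfies $(d)$, because it is isogenous to $A^8$ and because the abelian part of the reduction of $A^*$ is dual to that of $A$ (\cite{FC} II \S2). If it satisfies $(a)$, the projector onto $A$ extends by Lemma~\ref{hom} and cuts out a direct factor, which proves $(a)$ for $A$. So we suppose $A$ principally polarized. Fix a symmetric ample invertible sheaf $L$ on $A$, rigidified at the origin.

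Let $s$ be a non-generic point and let $R$ be the completion of the strict henselization of $\cO_{S,s}$. By excellence $\cO_{S,s}\rightarrow R$ is regular, and $R$ is a normal domain. The Galois group of $\Frac(R)$ acts through $I_s$. A discrete valuation ring dominating $R$ induces one of $K$ dominating $\cO_{S,s}$. Hence Proposition~\ref{local} applies. It gives a semi-abelian $R$-scheme $G$ with generic fibre $A\otimes\Frac(R)$, on which a power of $L$ extends to a rigidified ample sheaf.

Over a normal base, a rigidified extension of an invertible sheaf to a semi-abelian scheme is unique. Indeed the fibres are integral, so two extensions differ by the inverse image of a Weil divisor of the base, and this divisor is zero because of the rigidification. By this remark and Lemma~\ref{hom}, the identification of $G$ and its ample sheaf with $A$ and a power of $L$ holds over the normal ring $R\otimes_{\cO_{S,s}}K$.

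By Popescu's theorem~\cite{P}, $R$ is a filtered colimit of smooth $\cO_{S,s}$-algebras. By Lemma~\ref{limit}, $G$, its ample sheaf and the above identification are defined over a smooth $S$-scheme whose fibre at $s$ is non-empty. Such a scheme has a section over an \'etale neighbourhood of $s$. Since $S$ is quasi-compact, we find an \'etale covering of $S$ on which $A$ extends to a semi-abelian scheme and a fixed power of $L$ extends to a relatively ample rigidified sheaf. The two uniqueness statements provide a descent datum on this pair, and it is effective by~\cite{SGA1} Expos\'e VIII 7.8.
\end{proof}

\begin{thm}\label{potential}
Let $\ell$ be a prime invertible on $S$. The following conditions are equivalent:
\begin{description}
\item[$(a)$] $A$ extends to a semi-abelian scheme over the normalization of $S$ in the field $K(A[\ell^2])$;
\item[$(b)$] $A$ extends to a semi-abelian scheme over some integral scheme $S_1$ which is finite and surjective over $S$;
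\item[$(c)$] for each $s$, condition $(C_s)$ holds and the image of $I_s$ in $\GL(V_\ell(A))$ has a commutative subgroup of finite index.
\end{description}
\end{thm}

\begin{proof}
Let $S_1$ be the normalization of $S$ in a finite extension of $K$. If $s_1$ lies above $s$, then $I_{s_1}$ is an open subgroup of $I_s$. By restriction and extension of valuations, $(C_s)$ holds if and only if $(C_{s_1})$ holds for all $s_1$ above $s$. In $(b)$ we may normalize $S_1$, so Theorem~\ref{criterion} gives $(b)\Rightarrow(c)$. The implication $(a)\Rightarrow(b)$ is trivial.

Suppose $(c)$ and let $S_1$ be as in $(a)$. The elements of $I_{s_1}$ are congruent to 1 modulo $\ell^2$ on $T_\ell(A)$, so none of them has a non-trivial root of unity as an eigenvalue. Any two of them have non-zero powers which commute. Their logarithms then commute, and so do they. Theorem~\ref{criterion} applies over $S_1$.
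\end{proof}

\begin{rem}\label{sharp} \emph{(The hypotheses cannot be weakened)}
Unipotence of the inertia groups is not enough. Let $S$ be the Satake compactification of the complex moduli space of principally polarized abelian surfaces with level $n\geq3$. At a point of a boundary curve the local monodromy group is an integral Heisenberg group. It is unipotent but not virtually commutative. So the universal surface has no semi-abelian extension over any finite covering of $S$, although its moduli map to the Satake compactification is the identity.

Condition $(C_s)$ cannot be omitted either, as a well-known example shows. In characteristic $p$, Moret-Bailly~\cite{MB} has constructed a non-constant family of abelian surfaces over the projective line which is the quotient of a constant family by a subgroup of order $p$. Pull it back to the affine plane minus the origin. The $\ell$-adic monodromy is trivial. But a semi-abelian extension at the origin would make the family constant on the exceptional line of the blow-up, by Lemma~\ref{hom}.
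\end{rem}

\section{Extensions and biextensions}

We return to an arbitrary base scheme $S$. We use the following theorem of Koll\'ar (\cite{Ko} Corollary 48; see also~\cite{Gr}): \emph{if $X\rightarrow Y$ is a finite surjective morphism of separated excellent algebraic spaces and $X$ is AF, then $Y$ is AF.}

\subsection{The case of semi-abelian spaces}

\begin{thm}\label{repr}
Every semi-abelian $S$-space $G$ is a scheme. If $S$ is affine, $G$ is AF.
\end{thm}

\begin{proof}
It suffices to prove the second assertion. A space which is affine over an AF scheme is AF, so by Lemma~\ref{limit} we may suppose $S$ affine and of finite type over $\ZZ$. By Koll\'ar's theorem we may replace $S$ by the components of a finite covering. We may thus suppose that $S$ is normal and integral, and that the generic fibre of $G$ is an extension of an abelian variety $A$ by a split torus.

By Lemma~\ref{torus} this torus extends to a closed subtorus $T$ of $G$, and $G/T$ is a semi-abelian space which extends $A$. By Theorem~\ref{criterion}, $A$ also extends to a quasi-projective semi-abelian scheme. By Lemma~\ref{hom} this scheme is isomorphic to $G/T$. Since $G$ is affine over $G/T$, it is AF.
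\end{proof}

\begin{cor}\label{cons}
\begin{enumerate}
\item Every extension of a semi-abelian $S$-scheme by a semi-abelian $S$-scheme is a semi-abelian $S$-scheme.
\item The quotient of a semi-abelian $S$-scheme by a closed subgroup scheme, flat and of finite presentation over $S$, is a semi-abelian $S$-scheme.
\item Every fppf descent datum for semi-abelian schemes is effective.
\end{enumerate}
\end{cor}

\begin{proof}
In each case the fppf sheaf in question is an algebraic space by Artin's theorem (\cite{LM-B} 10.4 and 10.4.2). It is smooth, separated and of finite presentation, and its fibres are semi-abelian varieties.
\end{proof}

For a torus and an abelian scheme, assertion (1) is Theorem 1.2.6 of~\cite{B}.

\subsection{Extensions and biextensions by a semi-abelian scheme}

Raynaud's example shows that Theorem~\ref{repr} fails when unipotent fibres are allowed. They do no harm in a quotient which is already known to be a scheme.

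\begin{thm}\label{ext}
Let $G$ be a semi-abelian $S$-scheme and let $Q$ be a smooth separated $S$-group scheme of finite presentation with connected fibres. Every extension $E$ of $Q$ by $G$ is a scheme.
\end{thm}

\begin{proof}
The extension $E$ is a smooth separated group space of finite presentation with connected fibres. We may suppose $S$ affine and of finite type over $\ZZ$. We show that the inverse image $E_U$ of each affine open subset $U$ of $Q$ is AF. By Koll\'ar's theorem we may again pass to finite coverings of $S$. So we suppose $S$ normal and integral, with function field $K$, and we take $T\subset G$ as in the proof of Theorem~\ref{repr}. Since $E$ is affine over $E/T$, we are reduced to the case where $G_K$ is an abelian variety and $G$ is quasi-projective.

Over an algebraic closure of $K$, Chevalley's theorem gives a homomorphism from $E$ to an abelian variety whose kernel is affine. Its restriction to $G$ has finite kernel. By Poincar\'e's reducibility theorem we get, after a finite extension of $K$, a homomorphism $E_K\rightarrow G_K$ whose restriction to $G_K$ is the multiplication by an integer $n>0$. By Lemma~\ref{hom} it extends to $E\rightarrow G$. The kernel of the resulting homomorphism $E\rightarrow Q\times_SG$ is $G[n]$. So this homomorphism is quasi-finite and separated, hence quasi-affine. Thus $E_U$ is quasi-affine over the quasi-projective scheme $U\times_SG$, and it is AF.
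\end{proof}

\begin{cor}\label{biext}
Let $G$ and $Q$ be as in Theorem~\ref{ext}, and let $P$ be any commutative $S$-group scheme. Every biextension of $(P,Q)$ by $G$ is a scheme.
\end{cor}

\begin{proof}
One of its two partial group laws makes it an extension of $Q\times_SP$ by $G\times_SP$ over the base scheme $P$.
\end{proof}

\end{document}
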